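\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\av}[1]{\frac{1}{|#1|}\int_{#1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\centerline{\bf THE CALABI-YAU EQUATION FOR TAMING FORMS:}
\centerline{\bf PARTIAL REGULARITY AND A COUNTEREXAMPLE}

\bigskip\bigskip

\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} Tosatti, Weinkove and Yau reduced Donaldson's conjectured estimates for the symplectic Calabi-Yau equation to an integral bound on a potential. In dimension four we prove, with no such hypothesis, a uniform $L^p$ bound for some $p>1$, and smooth compactness outside a closed set of Hausdorff dimension less than three. We deduce the conjecture for all data with a circle symmetry. In every even dimension greater than four we show that the estimates are false, so the integral hypothesis cannot be removed there.

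\section{Introduction}

Yau's theorem \cite{Ya} prescribes the volume form of a K\"ahler metric in a given cohomology class. The problem still makes sense without integrability. Let $M$ be a compact connected $2n$-manifold. By \emph{data} we mean a triple $(\Omega,J,\sigma)$, where $J$ is an almost complex structure, $\Omega$ is a symplectic form taming $J$, and $\sigma$ is a volume form with $\int_M\sigma=\int_M\Omega^n$. A \emph{solution} is a smooth symplectic form $\ti\omega$, compatible with $J$, such that
\begin{equation}\label{CY}
\ti\omega^n=\sigma,\qquad [\ti\omega]=[\Omega].
\end{equation}
Donaldson \cite{D} proposed the following.

\begin{conjecture}\label{conj}
If $n=2$, solutions of \eqref{CY} satisfy $C^\infty$ a priori bounds depending only on the data.
\end{conjecture}

Solutions are unique, so the content of the conjecture is its uniformity. The bounds must hold simultaneously for all data in a set $\mathcal D$ that is compact in the $C^\infty$ topology. We call a constant \emph{uniform} if it depends only on $\mathcal D$.

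Weinkove \cite{We} treated the case where $\Omega$ is compatible with $J$ and the Nijenhuis tensor is small. The main theorem of Tosatti, Weinkove and Yau \cite{TWY} gives the bounds, for every $n$, in terms of the data and
$$I_\alpha(\varphi)=\int_Me^{-\alpha\varphi}\Omega^n,\qquad\text{where}\quad \ti\Delta\varphi=2n-2n\frac{\ti\omega^{n-1}\wedge\Omega}{\ti\omega^n},\quad\sup_M\varphi=0,$$
and $\alpha>0$ is arbitrary. They removed the dependence on $I_\alpha$ under a curvature condition, and left open whether this can be done in general, in any dimension. Later it was shown that much weaker integral bounds on $\varphi$ suffice \cite{TW2,GP}; see also \cite{To}. The conjecture has been verified for symmetric data on the Kodaira-Thurston manifold and related torus bundles \cite{TW1,FLSV,BFV,TW2}. Donaldson's tamed-to-compatible question, which motivated the conjecture, was recently answered in \cite{O} without using \eqref{CY}. The preprint \cite{WZZZ} announces a solution of the equation in dimension four when $\Omega$ is itself compatible with $J$. We have not verified that argument and make no use of it.

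Our first result needs no hypothesis on the potential or the curvature, and $\Omega$ is only assumed to tame $J$. Put $d^cf=-df\circ J$. A \emph{positive current} is a functional $T(\gamma)=\int\gamma(Y,JY)\,d\mathsf t(Y)$ on 2-forms, where $\mathsf t$ is a finite positive measure on the unit tangent bundle. It is \emph{closed} if it annihilates exact forms, and \emph{$dd^c$-closed} if it annihilates all forms $dd^cf$.

\begin{theorem}\label{T1}
Let $n=2$. There are uniform constants $p\in(1,2)$ and $C$ with the following properties.
\begin{enumerate}
\item[(i)] Every solution with data in $\mathcal D$ satisfies, on every ball of radius $r$,
$$\int_{B_r}|\ti\omega|^p\,\sigma\le Cr^2.$$
\item[(ii)] Every sequence of such solutions has a subsequence along which the data converge and the solutions converge in $L^q(M)$ for all $q<p$, and in $C^\infty_{\rm loc}(M\setminus\Sigma)$. Here $\Sigma$ is a closed set of Hausdorff dimension at most $4-p<3$.
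\item[(iii)] Take $\Sigma$ to be the smallest such set. If it is not empty, it supports a positive current, for the limiting $J$, which is $dd^c$-closed but not closed.
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) together exclude blow-up in the presence of a symmetry.

\begin{theorem}\label{T2}
Conjecture \ref{conj} holds for data invariant under any nontrivial circle action on $M$.
\end{theorem}

In higher dimensions the estimates fail, even for a fixed almost-K\"ahler background.

\begin{theorem}\label{T3}
For every $n\ge3$ there are a compact almost-K\"ahler $2n$-manifold $(M,\Omega,J)$ and a smooth path of volume forms $\sigma_t$, $0\le t\le t_0$, with $\sigma_{t_0}=\Omega^n$ and $\int_M\sigma_t=\int_M\Omega^n$, such that:
\begin{enumerate}
\item[(i)] for $t>0$ the data $(\Omega,J,\sigma_t)$ have a solution $\ti\omega_t$, and $\sup_M|\ti\omega_t|\ge ct^{-2}$ with $c>0$;
\item[(ii)] the data $(\Omega,J,\sigma_0)$ have no solution.
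\end{enumerate}
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item Theorem \ref{T3} answers the question raised in the remarks after Theorem 1 of \cite{TWY}. By that theorem, $I_\alpha(\varphi_t)\to\infty$ as $t\to0$ for every $\alpha>0$.
\item We neither prove nor disprove Conjecture \ref{conj} for general data in dimension four. Theorem \ref{T1} restricts how it could fail. For instance, $\Sigma$ cannot contain a hypersurface, and if nonempty it cannot lie in a disjoint union of finitely many points and embedded $J$-holomorphic curves (Lemma \ref{curves}).
\item Suppose that $b^+(M)=1$ and that $(\Omega,J)$ is almost-K\"ahler and invariant under a circle action. Theorem \ref{T2} and the continuity method of \cite{D} then solve \eqref{CY} for every normalized invariant $\sigma$.
\end{enumerate}
\end{remark}

Section 2 contains notation and a monotonicity formula. In section 3 we show that $\ti\omega-\Omega$ is $dd^c$-exact up to the differential of a uniformly \emph{bounded} 1-form. This is the key step, and it leads to the $L^p$ estimate. Section 4 gives a local regularity criterion. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in sections 5, 6 and 7.

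\section{The trace and a monotonicity formula}

We first recall uniqueness. For positive $(1,1)$-forms, the arithmetic-geometric means inequality gives
\begin{equation}\label{AMGM}
\omega_1\wedge\omega_2^{n-1}\ge(\omega_1^n)^{1/n}(\omega_2^n)^{1-1/n},
\end{equation}
with equality only if they are proportional. Integrating shows that two solutions with the same data coincide. From now until section 7 we take $n=2$.

\subsection{Notation}

Let $\omega$ be the positive multiple of $\Omega^{(1,1)}$ with $\omega^2=\sigma$. Let $g$ and $\ti g$ be the metrics of $\omega$ and $\ti\omega$. Balls are geodesic balls of $g$, and functions are integrated against $\sigma$. Put
$$u=\frac{\ti\omega\wedge\omega}{\sigma}.$$
The eigenvalues of $\ti g$ with respect to $g$ are $\lambda^{\pm1}$, and $u=\frac12(\lambda+\lambda^{-1})\ge1$. Thus $u$ is comparable to $|\ti\omega|_g$. There is a uniform $\kappa>0$ with $\Omega\wedge\ti\omega\ge\kappa u\sigma$, so $\int_Mu\le C$. If $\ti\Delta$ is the Laplacian of $\ti g$, then for functions $f$ and 1-forms $a,b$,
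\begin{gather*}
dd^cf\wedge\ti\omega=\tfrac12(\ti\Delta f)\sigma,\qquad |a\wedge b\wedge\ti\omega|\le\tfrac12|a|_{\ti g}|b|_{\ti g}\,\sigma,\\
(2u)^{-1}|a|_g^2\le|a|^2_{\ti g}\le2u|a|_g^2.
\end{gather*}
In local coordinates, for a unit vector $Y$,
\begin{equation}\label{Levi}
dd^cf(Y,JY)=D^2f(Y,Y)+D^2f(JY,JY)+O(|Df|).
\end{equation}

We use the following pointwise inequality from \cite[Lemma 3.3(ii)]{TWY}. It is specialized to $n=2$, where the two traces of $g$ and $\ti g$ with respect to each other agree.

\begin{lemma}\label{trace}
Let $\omega'$ be a positive $(1,1)$-form with $\omega'^2=\sigma$ on an open set, and put $u'=\ti\omega\wedge\omega'/\sigma$. Then $\ti\Delta\log u'\ge-Au'$, where $A$ depends only on $\mathcal D$ and on bounds for $\omega'$ and its derivatives.
\end{lemma}

Consequently, for $m>0$,
\begin{equation}\label{power}
\ti\Delta u'^m\ge m^2u'^m|d\log u'|_{\ti g}^2-mAu'^{m+1}.
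\end{equation}
By \eqref{Levi}, the function $\log u'+L|z-y|^2$ is $\ti g$-subharmonic on a small coordinate ball around $y$. Its radius and the constant $L$ depend on the same quantities as $A$.

\subsection{Monotonicity}

Fix $x\in M$ and take normal coordinates $z\in\mathbb C^2$ for $g$ at $x$, in which $J(x)$ is the standard structure $J_0$. Write $d_0^c$ for the operator of $J_0$, and $\omega_x$ for the standard constant K\"ahler form. The endomorphism $\Phi=\frac12(I-JJ_0)=I+O(|z|)$ satisfies $\Phi J_0=J\Phi$. Hence $\hat\omega=\ti\omega(\Phi\,\cdot,\Phi\,\cdot)$ is a positive $(1,1)$-form for $J_0$, and $|\hat\omega-\ti\omega|\le C|z|u$.

The next lemma is a version of the monotonicity formula of Lelong and Skoda \cite{Sk}. The test function is Chirka's (see \cite{IR}); a similar one is used in \cite{O}.

\begin{lemma}\label{mono}
Given $A'\ge0$, there are $r_0,C>0$ such that the following holds for $\rho\le r\le r_0$. If $W\ge0$ is Lipschitz and $\ti\Delta W\ge-A'uW$ weakly on $B_r(x)$, then
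\begin{equation}\label{monoeq}
\rho^{-2}\int_{B_\rho(x)}Wu\le Cr^{-2}\int_{B_r(x)}Wu.
\end{equation}
Moreover,
\begin{equation}\label{Lelong}
\int_{B_{r_0/2}(x)}dd_0^c\log|z|\wedge\hat\omega+\int_M\frac{u}{\mathrm{dist}(x,\cdot)}\le C.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\rho\le r/2$. For $t=(|z|^2+\rho^2)^{1/2}$ we have
$$dd_0^c\log t\ge c\rho^2t^{-4}\omega_x,\qquad dd_0^ct\ge ct^{-1}\omega_x.$$
Replacing $dd_0^cf\wedge\hat\omega$ by $dd^cf\wedge\ti\omega$ costs at most $C(|z||D^2f|+|Df|)u\sigma$. Put $\psi=\log(t/2r)+L(t-2r)$. On $B_r$ we have $\psi\le0$ and $|\psi|\le(2r+4Lr^2)/t$. Choosing first $L$ large and then $r_0$ small gives
$$dd^c\psi\wedge\ti\omega\ge dd_0^c\log t\wedge\hat\omega+A'|\psi|u\sigma.$$
Let $\zeta$ be a cutoff supported in $B_r$ and equal to $1$ on $B_{r/2}$. Since $\zeta\psi\le0$,
$$\int W\,dd^c(\zeta\psi)\wedge\ti\omega\le\frac{A'}2\int\zeta|\psi|Wu.$$
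The terms containing derivatives of $\zeta$ are at most $Cr^{-2}Wu$. Therefore
$$\int\zeta W\,dd_0^c\log t\wedge\hat\omega\le Cr^{-2}\int_{B_r}Wu,$$
which implies \eqref{monoeq}. Taking $W=1$, $r=r_0$ and $\rho\to0$ bounds the first term of \eqref{Lelong}. Summing $\int_{B_\rho}u\le C\rho^2$ over dyadic annuli bounds the second.
\end{proof}

\section{An integral estimate of the metric}

Writing an exact $(1,1)$-form as $dd^c$ of a function plus a nonlocal correction goes back to \cite{We,Le}. For the potential used below, the correction is an operator of order $-2$ applied to $u$. The bound $\int_{B_r}u\le Cr^2$ fails by a logarithm to control such an operator. We recover this loss from a cancellation in the kernel.

\begin{lemma}\label{decomp}
We can write $\ti\omega=\Omega-dd^cF+d\eta$, where
$$F\ge-C,\qquad\int_M|F|\le C,\qquad|\eta|_g\le C.$$
Up to terms bounded in $C^\infty$, both $F$ and $\eta$ are obtained from $u$ by classical pseudodifferential operators of order $-2$ determined by the data.
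\end{lemma}

\begin{proof}
Write $\operatorname{tr}\xi=\xi\wedge\omega/\sigma$, and write $\xi^a$ for the $(2,0)+(0,2)$ part of a 2-form $\xi$. Its self-dual part for $g$ is $\xi^+=(\operatorname{tr}\xi)\omega+\xi^a$. The operator $\Delta=2\operatorname{tr}dd^c$ is elliptic with no zeroth order term, so $1-\Delta$ is invertible. Set
$$F=2(1-\Delta)^{-1}(u-\operatorname{tr}\Omega).$$
The maximum principle gives $F\ge-C$, and the $L^1$ bound follows from that of $u$.

The form $\gamma=\ti\omega-\Omega+dd^cF$ is exact. If $G$ is the Hodge Green operator of $g$, then $d^*G{*}\gamma=0$. Hence $\gamma=d\eta$ with
$$\eta=2d^*G\gamma^+,\qquad\gamma^+=\tfrac12F\omega+(dd^cF)^a-\Omega^a.$$
The first term of $\gamma^+$ contributes an operator of order $-3$ applied to $u$. Such an operator has kernel $O(\mathrm{dist}^{-1})$, so this contribution is bounded by \eqref{Lelong}. The last term contributes a bounded form.

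For the middle term, write the $(1,0)$ part of $dF$ as $F_k\theta^k$ in a coframe of $(1,0)$-forms. Then
$$(dd^cF)^{(0,2)}=-2\sqrt{-1}\,F_k(d\theta^k)^{(0,2)},$$
which involves only first derivatives of $F$ of type $(1,0)$. The principal part of $d^*$ on $(0,2)$-forms also involves only derivatives of type $(1,0)$. So the middle term contributes an operator of order $-2$ applied to $u$. In the coordinates of section 2.2, its principal part at $x$ is a combination of the operators $\partial_{z_j}\partial_{z_k}\Delta_0^{-2}$ and their conjugates, where $\Delta_0$ is the flat Laplacian. The fundamental solution of $\Delta_0^2$ on $\mathbb R^4$ is a multiple of $\ell=\log|z|^2$, and $\partial_{z_j}\partial_{z_k}\ell=-\bar z_j\bar z_k/|z|^4$. The rest of the kernel is $O(|z|^{-1})$.

By \eqref{Lelong}, it therefore suffices to bound
\begin{equation}\label{kernel}
\int\zeta\,\frac{\bar z_j\bar z_k}{|z|^4}\,\omega_x\wedge\ti\omega,
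\end{equation}
where $\zeta$ is a fixed cutoff supported in $B_{r_0/2}(x)$ and equal to $1$ near $x$. Let $\partial,\bar\partial$ be the flat operators, and put $\phi=\bar z_j\bar z_k/|z|^2$. Then $|\phi|\le1$ and $\partial\phi=-\phi\,\partial\ell$. Since $2\omega_x=\sqrt{-1}|z|^2(\partial\bar\partial\ell+\partial\ell\wedge\bar\partial\ell)$, we obtain
$$\frac{\bar z_j\bar z_k}{|z|^4}\,\omega_x=\phi\,dd_0^c\log|z|-\frac{\sqrt{-1}}2d(\phi\,\bar\partial\ell)+\frac{\sqrt{-1}}2\bar\partial(\phi\,\bar\partial\ell).$$
All three terms are $O(|z|^{-2})$. In the first and the third we may replace $\ti\omega$ by $\hat\omega$, at the cost of $C\int u/|z|$. The first is then bounded by \eqref{Lelong}, because $dd_0^c\log|z|\wedge\hat\omega\ge0$. The third vanishes by type. In the second we use $d\ti\omega=0$ to move the derivative onto $\zeta$. There is no boundary term at the origin, since $\phi\,\bar\partial\ell=O(|z|^{-1})$, and the result is at most $C\int u$. This bounds \eqref{kernel}.
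\end{proof}

We now use an integral form of the second order estimate of \cite{Ya,TWY}. The Sobolev step follows \cite{TW2}. Here $A$ is the constant of Lemma \ref{trace} for $\omega'=\omega$.

\begin{lemma}\label{higher}
Suppose that $\ti\omega=\Omega'-dd^cF'+d\eta'$, where
$$\Omega'\wedge\ti\omega\ge(\kappa'u-K)\sigma,\qquad F'\ge-K,\qquad\int_M|F'|\le K,\qquad|\eta'|_g\le h,$$
for positive constants $\kappa',K,h$. If $0<\varepsilon\le\kappa'^2/(4Ah^2)$, then $\int_Mu^{1+\varepsilon}\le C$, where $C$ depends only on $\mathcal D,\kappa',K,h$.
\end{lemma}

\begin{proof}
Put $a=\kappa'/(2h^2)$ and $U=aF'+\varepsilon\log u$. Wedging the decomposition with $\ti\omega$ and using Lemma \ref{trace} gives
$$(\ti\Delta U)\sigma\ge\big((2a\kappa'-\varepsilon A)u-2a(K+1)\big)\sigma+2a\,d\eta'\wedge\ti\omega.$$
Multiply by $e^U$ and integrate. The last term satisfies
$$2a\Big|\int e^Ud\eta'\wedge\ti\omega\Big|\le a\int e^U|dU|_{\ti g}|\eta'|_{\ti g}\le\int e^U\Big(\tfrac12|dU|_{\ti g}^2+a^2h^2u\Big).$$
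Since $2a\kappa'-\varepsilon A-a^2h^2\ge a\kappa'$, it follows that
\begin{equation}\label{weighted}
\int e^U\Big(\tfrac12|dU|^2_{\ti g}+a\kappa'u\Big)\le2a(K+1)\int e^U.
\end{equation}
As $|dU|_g\le\sqrt{2u}\,|dU|_{\ti g}$, this implies $\int|de^U|_g\le C\int e^U$. By the Sobolev inequality, $\|e^U\|_{4/3}\le C\|e^U\|_1$. Also $\int|U|\le C$. Hence for any $N>0$,
$$\|e^U\|_1\le Ce^N+\|e^U\|_{4/3}\,|\{U>N\}|^{1/4}\le Ce^N+CN^{-1/4}\|e^U\|_1.$$
Taking $N$ large gives $\int e^U\le C$. Now \eqref{weighted} and $F'\ge-K$ finish the proof.
\end{proof}

Lemmas \ref{decomp} and \ref{higher} give $\int_Mu^p\le C$ for a uniform $p\in(1,2)$. By \eqref{power}, Lemma \ref{mono} applies to $W=u^{p-1}$. Therefore
\begin{equation}\label{Morrey}
\int_{B_r(x)}u^p\le Cr^2,
\end{equation}
which is Theorem \ref{T1}(i). H\"older's inequality now gives, for $1\le q<p$,
\begin{equation}\label{Morreyq}
\int_{B_r(x)}u^q\le Cr^{2+\gamma_q},\qquad\gamma_q=2-2q/p>0.
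\end{equation}
The kernel of an operator of order $-2$ is $O(\mathrm{dist}^{-2})$, with gradient $O(\mathrm{dist}^{-3})$. So \eqref{Morreyq} with $q=1$ yields
\begin{equation}\label{Holder}
\|F\|_{C^{0,\gamma_1}}+\|\eta\|_{C^{0,\gamma_1}}\le C.
\end{equation}

\section{A local regularity criterion}

Fix $q\in(1,p)$. We first show that a set of small capacity carries little of the mass of $\ti\omega$.

\begin{lemma}\label{cap}
Let $r$ be small. Let $W$ be Lipschitz and $\ti g$-subharmonic on $B_{2r}(x)$, with $0\le W\le Ku^{q-1}$, and put $\nu=Wu\sigma$. For every Lipschitz function $f$ compactly supported in $B_{2r}(x)$,
$$\nu\big(B_r(x)\cap\{f\ge1\}\big)\le C\Big(r^{-2}\log(1/r)\,\nu(B_{2r}(x))+r^3\Big)\int|df|_g^2,$$
where $C$ depends only on $\mathcal D$, $q$ and $K$.
\end{lemma}

\begin{proof}
Let $\nu'$ be the restriction of $\nu$ to the set on the left, and let $m$ be its mass. Let $N$ be the Newtonian potential of $\nu'$ in coordinates. For $y\in B_r(x)$ and $\rho\le r$, Lemma \ref{mono} and \eqref{Morreyq} give
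$$\nu(B_\rho(y))\le C\min\big\{(\rho/r)^2\nu(B_{2r}(x)),\ \rho^{2+\gamma_q}\big\}.$$
Use the second bound for $\rho\le r^{3/\gamma_q}$ and the first for larger $\rho$. Summing over dyadic annuli gives
$$N\le C\big(r^{-2}\log(1/r)\,\nu(B_{2r}(x))+r^3\big)\quad\text{on }B_r(x).$$
Finally $m\le\int f\,d\nu'\le\|Df\|_2\|DN\|_2$, and $\|DN\|_2^2=\int N\,d\nu'\le m\sup_{B_r(x)}N$.
\end{proof}

Work in normal coordinates at $x$. A 2-form $\omega_0$ with constant coefficients is \emph{admissible at $y$} if at $y$ it is a positive $(1,1)$-form with square $\sigma(y)$. Define
$$V(s)=\min(s^2,s^q),\qquad E(y,\rho,\omega_0)=\rho+\av{B_\rho(y)}V(|\ti\omega-\omega_0|).$$
Note that $V(s+s')\le4V(s)+4V(s')$.

\begin{proposition}\label{epsreg}
For each $K\ge1$ there is $\delta>0$ with the following property. Suppose that $\omega_0$ is admissible at $x$, that $|\omega_0|\le K$, and that for some $r<1/3$,
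$$E(x,r,\omega_0)\log(1/r)\le\delta.$$
Then $\ti\omega$ satisfies $C^\infty$ bounds on $B_{r/8}(x)$ depending only on $\mathcal D$, $q$, $K$ and $r$.
\end{proposition}

\begin{proof}
Constants may now depend on $K$ and $q$. We claim that there are $\tau\in(0,1/8)$ and $\delta_0>0$ with the following property. Let $\omega_0$ be admissible at a point $y$ near $x$, with $|\omega_0|\le2K$. Let $\rho\le\tau$, and suppose that $E=E(y,\rho,\omega_0)$ satisfies $E\log(1/\rho)\le\delta_0$. Then there is a form $\omega_1$, admissible at $y$, with
\begin{equation}\label{decay}
|\omega_1-\omega_0|\le C\sqrt E,\qquad E(y,\tau\rho,\omega_1)\le E/2.
\end{equation}
In proving this we center all balls at $y$, and we use $\rho\le E\le\delta_0$.

\medskip\noindent\emph{Step 1: the trace is small.}
Let $\omega'$ be the positive multiple of $\omega_0^{(1,1)}$ with $\omega'^2=\sigma$. Then $|\omega'-\omega_0|\le C\rho$ on $B_\rho$. With $u'$ as in Lemma \ref{trace}, put
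$$t=u'-1,\qquad w=u'^{q-1}-1.$$
The functions $u'$ and $u$ are comparable. If $\lambda^{\pm1}$ are the eigenvalues of $\ti\omega$ with respect to $\omega'$, then $t=(\lambda-1)^2/(2\lambda)$. Hence $V(|\ti\omega-\omega'|)$, $t+t^q$ and $wu$ are all comparable. In particular,
$$\int_{B_\rho}(wu+t)\le C\rho^4E,\qquad\int_{B_\rho}u^q\le C\rho^4.$$
By \eqref{power}, $\ti\Delta w\ge(q-1)^2|d\log u'|^2_{\ti g}-Cu^q$. Integrating against a cutoff gives
$$\int_{B_{\rho/2}}|d\log u'|_{\ti g}^2\le C\rho^2E.$$

The function $W=(u'e^{L|z-y|^2})^{q-1}-1$ is subharmonic, and $w\le W\le w+C\rho^2u^{q-1}$. So $\nu=Wu\sigma$ satisfies $\nu(B_\rho)\le C\rho^4E$. Let $\zeta$ be a cutoff supported in $B_{\rho/2}$ and equal to $1$ on $B_{\rho/4}$. For $\varepsilon\in(0,1)$ put
$$f=\zeta\min\Big(1,\frac{\log u'}{\log(1+\varepsilon)}\Big).$$
The metrics $g$ and $\ti g$ are comparable where $u'\le2$. Hence $\int|df|_g^2\le C\varepsilon^{-2}\rho^2E$, and Lemma \ref{cap} gives
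$$\nu(B_{\rho/4}\cap\{t\ge\varepsilon\})\le C\varepsilon^{-2}\delta_0\,\rho^4E.$$
We have $V(t)\le\varepsilon t$ where $t<\varepsilon$, and $V(t)\le CWu$ everywhere. Taking $\varepsilon=\delta_0^{1/3}$, we conclude that
\begin{equation}\label{smalltrace}
\av{B_{\rho/4}}V(t)\le C\delta_0^{1/3}E.
\end{equation}

\medskip\noindent\emph{Step 2: harmonic approximation.}
Let $g_0$ be the flat metric defined by $\omega_0$ and $J(y)$. Let $\xi^+$ be the $g_0$-self-dual part of the closed form $\xi=\ti\omega-\omega_0$. For the metric of $\omega'$, the self-dual part of $\ti\omega-\omega'$ is $t\omega'$. Therefore $|\xi^+|\le C(t+\rho)$, and \eqref{smalltrace} also holds with $|\xi^+|$ in place of $t$.

Let $G_0$ be the Green operator of $(\mathbb R^4,g_0)$, and put
$$\xi_1=2dd^*G_0(1_{B_{\rho/4}}\xi^+).$$
This form is closed and has self-dual part $1_{B_{\rho/4}}\xi^+$. Split $\xi^+$ according to whether $|\xi^+|\le1$, and apply the Calder\'on-Zygmund inequality in $L^2$ and in $L^q$ to the two pieces. This gives
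$$\int V(|\xi_1|)\le C\delta_0^{1/3}\rho^4E.$$
On $B_{\rho/4}$ the form $h=\xi-\xi_1$ is closed and anti-self-dual, hence harmonic. Since $s\le\sqrt E+V(s)/\sqrt E$, the average of $|h|$ is at most $C\sqrt E$. Thus $|h|+\rho|Dh|\le C\sqrt E$ on $B_{\rho/8}$.

The form $h(y)$ is of type $(1,1)$ at $y$, and $h(y)\wedge\omega_0=0$. So a multiple $\omega_1$ of $\omega_0+h(y)$ is admissible at $y$, and $|\omega_1-\omega_0-h(y)|\le CE$. It follows that
$$E(y,\tau\rho,\omega_1)\le\tau E+C\big(\tau^2+\delta_0+\tau^{-4}\delta_0^{1/3}\big)E.$$
Choosing first $\tau$ and then $\delta_0$ proves \eqref{decay}.

\medskip\noindent\emph{Step 3: iteration.}
Let $y\in B_{r/2}(x)$. There is a form $\omega_y$ admissible at $y$ within $Cr$ of $\omega_0$, and $E(y,r/2,\omega_y)\le CE(x,r,\omega_0)$. If $\delta$ is small we may apply \eqref{decay} repeatedly. Indeed, at each step $E$ is halved, $\log(1/\rho)$ at most doubles, and the changes in the admissible form are summable. Campanato's criterion then gives a $C^{0,\beta}$ bound for $\ti\omega$ on $B_{r/4}(x)$, for some $\beta>0$.

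On a smaller ball write $\ti\omega=d\alpha$, with $\alpha$ coclosed for the flat metric and bounded in $C^{1,\beta}$. Let $\dot\alpha$ be a coordinate derivative of $\alpha$. Differentiating $\ti\omega^a=0$ and $\ti\omega^2=\sigma$ expresses the $\ti g$-self-dual part of $d\dot\alpha$ as a smooth function of $z$ and $\ti\omega$. Together with $d^*\dot\alpha=0$, this is a first order elliptic system with $C^{0,\beta}$ coefficients. Schauder estimates and induction give all higher bounds.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Part (i) is \eqref{Morrey}. Let $\ti\omega_k$ be a sequence of solutions. We pass to subsequences without comment, and assume that the data converge to $(\Omega,J,\sigma)$.

\subsection{The size of the singular set}

Choose finitely many positive $(1,1)$-forms $\omega^i$ for $J$, including $\omega$, which span the real $(1,1)$-forms at every point. Let $u_k^i$ be the function of Lemma \ref{trace} for the normalized $J_k$-invariant part of $\omega^i$, and put $v_k=(\log u_k^i)_i$. Integrating \eqref{power} with $m=p-1$ gives $\int u_k^{p-1}|dv_k|_{\ti g_k}^2\le C$. By Young's inequality,
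$$|dv_k|_{g_k}^p\le u_k^{p-2}|dv_k|_{g_k}^2+u_k^p\le2u_k^{p-1}|dv_k|^2_{\ti g_k}+u_k^p.$$
So the measures
$$\mu_k=\big(|dv_k|_{g_k}^p+|dv_k|^2_{\ti g_k}\big)\sigma_k$$
converge weakly to a finite measure $\mu$, and $v_k\to v$ weakly in $W^{1,p}$ and almost everywhere. The $u_k^i$ determine $\ti\omega_k$ linearly. Hence $\ti\omega_k\to\ti\omega_\infty$ almost everywhere, and by (i) in $L^q$ for every $q<p$. Write $u_\infty=\lim u_k$, and fix $q\in(1,p)$.

Call $x$ \emph{good} if, for some $d>4-p$, we have $\mu(B_r(x))\le r^d$ for all small $r$. By the Vitali covering lemma, the remaining points form a set of Hausdorff dimension at most $4-p$. To prove (ii), it suffices to bound the $\ti\omega_k$ in $C^\infty$ near each good point $x$. Constants may now depend on $x$, and balls are centered there.

By the Poincar\'e inequality, the mean oscillation of $v$ on $B_r$ is at most $Cr^{(d+p-4)/p}$. So the averages of $v$ converge at a polynomial rate. It follows that there are a constant form $\omega_0$ and $\beta\in(0,1]$ with
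\begin{equation}\label{inmeasure}
\av{B_r}\min(1,|\ti\omega_\infty-\omega_0|)\le Cr^\beta.
\end{equation}
Since $\omega_0$ is a limit of values of $\ti\omega_\infty$ at points tending to $x$, it is admissible at $x$.

It remains to control the region where $u_\infty$ is large. Put $K_0=2\,\omega_0\wedge\omega(x)/\sigma(x)$. On a small ball where $e^{L|z|^2}\le2$, consider the subharmonic functions and measures
$$W_k=\Big((u_ke^{L|z|^2})^{q-1}-(4K_0)^{q-1}\Big)_+,\qquad\nu_k=W_ku_k\sigma_k.$$
They converge to $W$ and $\nu=Wu_\infty\sigma$, the latter in $L^1$. Let $\theta_k$ be a fixed Lipschitz function of $u_k$ which equals $0$ for $u_k\le K_0$ and $1$ for $u_k\ge2K_0$. Then $\theta_k=1$ wherever $W_k>0$.

Fix a small $r$. By \eqref{inmeasure}, $\theta_k$ vanishes on half of $B_{2r}$ for large $k$. Let $\zeta$ be a cutoff supported in $B_{2r}$ and equal to $1$ on $B_r$. The Poincar\'e inequality gives $\int|d(\zeta\theta_k)|^2_{g_k}\le C\mu_k(B_{2r})$, because $u_k$ is bounded where $d\theta_k\ne0$. Apply Lemma \ref{cap} with $f=\zeta\theta_k$ and let $k\to\infty$:
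$$\nu(B_r)\le Cr^{d-2}\log(1/r)\,\nu(B_{2r})+Cr^{d+3}.$$
Since $d>2$, for small $r$ this gives $\nu(B_r)\le2^{-6}\nu(B_{2r})+Cr^5$. By iteration, $\nu(B_r)\le Cr^5$.

We also have
$$V(|\ti\omega_\infty-\omega_0|)\le C\min(1,|\ti\omega_\infty-\omega_0|)+CWu_\infty.$$
Hence the excess $E(x,r,\omega_0)$ of $\ti\omega_\infty$ is at most $Cr^\beta$. Fix $r$ so small that $Cr^\beta\log(1/r)<\delta/2$, where $\delta$ is the constant of Proposition \ref{epsreg} for $K=|\omega_0|+1$. By $L^q$ convergence, the proposition applies to $\ti\omega_k$ for all large $k$, with admissible forms tending to $\omega_0$. This proves (ii).

\subsection{The current on the singular set}

Suppose that every $dd^c$-closed positive current supported on $\Sigma$ is closed. We show that $\Sigma$ is empty. The duality argument is of the type introduced in \cite{Su,HL}.

Let $F_k,\eta_k$ be given by Lemma \ref{decomp}, and fix $h>0$ with $\kappa^2/(16Ah^2)\ge4$. By \eqref{Holder}, after passing to a subsequence there is a smooth 1-form $\eta^0$ with $|\eta_k-\eta^0|_{g_k}\le h$ for all $k$. We choose this subsequence at the start, before defining $\Sigma$.

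Assume that $\Sigma\neq\emptyset$. Let $\mathcal P$ be the compact convex set of positive currents supported on $\Sigma$ with $T(\Omega)=1$, and put $\Theta=\frac12\Omega+d\eta^0$. By the minimax theorem,
$$\sup_{\psi\in C^\infty(M)}\ \min_{T\in\mathcal P}T(\Theta+dd^c\psi)=\min_{T\in\mathcal P}\ \sup_{\psi\in C^\infty(M)}T(\Theta+dd^c\psi)\ge\tfrac12.$$
Indeed, the inner supremum on the right is infinite unless $T$ is $dd^c$-closed. In that case $T$ is closed and $T(\Theta)=\frac12$.

So for some $\psi$, the form $\Theta+dd^c\psi$ is positive on all complex lines over $\Sigma$. The same holds on a neighborhood of $\Sigma$, and for the $k$-th data when $k$ is large. Outside this neighborhood the $u_k$ are bounded. Hence $\Omega_k'=\Omega_k+d\eta^0+dd^c\psi$, formed with $J_k$, satisfies
\begin{gather*}
\Omega_k'\wedge\ti\omega_k\ge(\tfrac\kappa2u_k-K)\sigma_k,\\
\ti\omega_k=\Omega_k'-dd^c(F_k+\psi)+d(\eta_k-\eta^0),
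\end{gather*}
with $K$ independent of $k$. Lemma \ref{higher} gives $\int u_k^5\le C$.

We finish by Moser iteration; compare \cite{BD}. Drop the index $k$. For $m\ge4$, integrating \eqref{power} gives
$$\int|du^{(m-1)/2}|_g^2\le Cm^2\int u^m|d\log u|^2_{\ti g}\le Cm\int u^{m+1}.$$
With $b=m+1$, the Sobolev inequality yields
$$\int u^{2b-4}\le Cb^2\Big(\int u^b\Big)^2.$$
Taking $b=4+2^j$ for $j=0,1,\dots$ gives $\sup_Mu\le C$. A bound on $u$ implies $C^\infty$ bounds on $\ti\omega$, by \cite[Theorem 4.1 and section 5]{TWY}. This contradicts $\Sigma\ne\emptyset$ and proves (iii).\hfill$\square$

\section{Proof of Theorem \ref{T2}}

\begin{lemma}\label{curves}
Let $Z$ be a finite disjoint union of points and compact embedded $J$-holomorphic curves. Every $dd^c$-closed positive current $T$ supported on $Z$ is closed.
\end{lemma}

\begin{proof}
Test $T$ with a function equal to $\mathrm{dist}(\cdot,Z)^2$ near $Z$. By \eqref{Levi}, the measure $\mathsf t$ is concentrated on vectors tangent to $Z$. So $T$ is integration over the curves against a density. This density is a harmonic distribution, hence constant on each curve.
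\end{proof}

Suppose that Theorem \ref{T2} fails. Then some sequence of solutions with invariant data has $\Sigma\ne\emptyset$. By uniqueness the solutions are invariant, and so is $\Sigma$. By Theorem \ref{T1}(iii), it suffices to show that every $dd^c$-closed positive current $T$ supported on $\Sigma$ is closed.

Let $X$ generate the action, and put $M_0=\{X\ne0\}$. Since $X$ preserves $J$, the fields $X$ and $JX$ commute. They generate an action $\Phi$ of $\mathbb R^2$, whose orbits in $M_0$ are $J$-holomorphic curves.

\medskip\noindent\emph{Step 1: $T$ is tangent to the orbits over $M_0$.}
Take a flow box with projection $\pi$ onto a disc in $\mathbb R^2$, whose fibers are pieces of orbits. Let $\zeta\ge0$ be a cutoff supported in the box. The set $\Sigma$ is $X$-invariant and $\mathcal H^3(\Sigma)=0$. Hence the compact set $S=\pi(\Sigma\cap\operatorname{supp}\zeta)$ has Lebesgue measure zero.

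Choose a smooth $f>0$ on the closed disc with $f\ge1$ on $S$ and $\int f$ arbitrarily small. By \cite{CNS} there is a smooth convex $\psi$ with $\det D^2\psi=f$ and zero boundary values. Its flat Laplacian is at least $2$ on $S$. By the Aleksandrov maximum principle and convexity, $\psi$ is arbitrarily small in $C^1$ on $\pi(\operatorname{supp}\zeta)$.

Since $\ker d\pi$ is $J$-invariant, the vectors $\pi_*Y$ and $\pi_*JY$ either both vanish or form a basis of bounded distortion. So \eqref{Levi} gives
$$0=T\big(dd^c(\zeta\,\psi\circ\pi)\big)\ge c\int\zeta|\pi_*Y|^2d\mathsf t-C\|\psi\|_{C^1(\pi(\operatorname{supp}\zeta))}.$$
Thus $\pi_*Y=0$ for $\mathsf t$-almost every $Y$ over the box. The restriction $T_1$ of $T$ to $M_0$ therefore has the form
$$T_1(\gamma)=\int_{M_0}\gamma(X,JX)\,d\mu,\qquad\int_{M_0}|X|^2d\mu<\infty,$$
for a Radon measure $\mu$ on $M_0$.

\medskip\noindent\emph{Step 2: $T$ is closed.}
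We have $dd^c\phi(X,JX)=X^2\phi+(JX)^2\phi$. So if $\phi\ge0$ is smooth and compactly supported in $M_0$, then $s\mapsto\int\phi\circ\Phi_s\,d\mu$ is a nonnegative harmonic function on $\mathbb R^2$. It is therefore constant, and $\mu$ is $\Phi$-invariant.

In particular $T_1$ is invariant under the circle. To prove that it is closed, it suffices to test it on $d\alpha$ with $\alpha$ invariant. Put $f=\alpha(X)$. Then $d\alpha(X,JX)=-(JX)f$, and this is $O(|X|^2)$. Choose smooth functions $\chi_j$ vanishing near $0$, with $0\le\chi_j'\le1$ and $\chi_j'\to1$ away from $0$. Each $\chi_j(f)$ has compact support in $M_0$, so invariance gives $\int\chi_j'(f)\,(JX)f\,d\mu=0$. The set where $f=0$ and $(JX)f\ne0$ is met by each flow line of $JX$ at only countably many times. By invariance and Fubini's theorem it is $\mu$-null. Dominated convergence now gives $T_1(d\alpha)=0$.

It follows that $T-T_1$ is a $dd^c$-closed positive current supported on the fixed set of the action. That set is a finite disjoint union of points and embedded $J$-holomorphic curves. By Lemma \ref{curves}, $T-T_1$ is closed, and hence so is $T$.\hfill$\square$

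\section{Proof of Theorem \ref{T3}}

Taking products with a flat K\"ahler torus reduces the construction to $n=3$. The domain below is a non-Weinstein Liouville domain of the kind constructed in \cite{Ge,Hu}. The singular limit has the exponent $4/3$ of Pogorelov's example for the real Monge-Amp\`ere equation.

\subsection{A local model}

Let $\mathsf A\in SL(3,\mathbb Z)$ be the companion matrix of $x^3-x-1$. It has one real eigenvalue $\alpha>1$, and two complex ones of modulus $\alpha^{-1/2}$. Choose linear coordinates $(\theta,x)\in\mathbb R\times\mathbb R^2$ on $\mathbb R^3$ in which $\mathsf A(\theta,x)=(\alpha\theta,\alpha^{-1/2}Rx)$, with $R$ a rotation. Let $N$ be the quotient of $(\mathbb R^3/\mathbb Z^3)\times\mathbb R\times\mathbb R^2$ by
$$(\theta,x,s,y)\mapsto(\alpha\theta,\ \alpha^{-1/2}Rx,\ s-\log\alpha,\ Ry).$$
The function $r=|y|$ is well defined and proper on $N$. For $i=1,2$ put
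$$a^0=ds,\qquad a^i=dy^i-\tfrac52y^ids,\qquad b^0=e^sd\theta,\qquad b^i=e^{-s/2}dx^i.$$
The deck transformation fixes $a^0$ and $b^0$, and rotates both $(a^1,a^2)$ and $(b^1,b^2)$ by $R$. So there is an almost complex structure $J$ on $N$ whose $(1,0)$-forms are spanned by the $a^j+\sqrt{-1}\,b^j$. A form $\sum H_{jk}a^j\wedge b^k$ is compatible with $J$ exactly when $H$ is symmetric and positive definite.

For a radial function $\phi(y)$ with partial derivatives $\phi_i$, define a 1-form on $N$ by
$$\lambda(\phi)=Qb^0+\phi_1b^1+\phi_2b^2,\qquad Q=\tfrac52r\phi'-3\phi.$$
Using $db^0=a^0\wedge b^0$ and $db^i=-\frac12a^0\wedge b^i$, we find $d\lambda(\phi)=\sum H_{jk}a^j\wedge b^k$, where
$$H_{00}=Q+\tfrac52rQ',\qquad H_{i0}=Q_i,\qquad H_{0i}=\tfrac52y^j\phi_{ij}-\tfrac12\phi_i,\qquad H_{ij}=\phi_{ij}.$$
The definition of $Q$ gives $H_{i0}=H_{0i}$. Hence $d\lambda(\phi)$ is $J$-invariant for every $\phi$. At $y=(r,0)$,
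$$H=\begin{pmatrix}Q+\frac52rQ'&Q'&0\\Q'&\phi''&0\\0&0&\phi'/r\end{pmatrix}.$$
Since $Q'=\frac52r\phi''-\frac12\phi'$, we obtain
\begin{equation}\label{det}
\det H=\frac{\phi'}r\Big(Q\phi''+\frac12Q'\phi'\Big)=\frac1{2r}\big(Q\phi'^2\big)'.
\end{equation}

For $t\ge0$, define $\tau\ge t$ and $\phi_t$ by
$$r^2=4\tau^5(\tau-t),\qquad\phi_t=3\tau^4-\tfrac{10}3t\tau^3.$$
We have $d(r^2)/d\tau=4\tau^4(6\tau-5t)$. So $\phi_t$ is smooth in $(t,y)$ on $\{t\ge0\}$ except at $(0,0)$, and $\phi_0=3(r/2)^{4/3}$. Direct differentiation gives
$$\phi_t'=r\tau^{-2},\qquad Q=\tau^4,\qquad Q\phi_t'^2=r^2.$$
By \eqref{det}, $\det H=1$. Since also $H_{00}>0$ and $\phi_t'/r>0$, the matrix $H$ is positive definite. Thus the forms $d\lambda(\phi_t)$, for $t>0$, are compatible with $J$ and \emph{all have the same volume form}. On the other hand,
\begin{equation}\label{blowup}
H=\mathrm{diag}(t^4,t^{-2},t^{-2})\quad\text{on }\{r=0\}.
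\end{equation}

\subsection{Closing up}

Let $\chi(r)$ be a cutoff equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Put
$$\lambda_t=\lambda\big(\chi\phi_t+(1-\chi)\phi_0\big).$$
As $t\to0$, $\phi_t\to\phi_0$ smoothly on $\{1\le r\le2\}$. So there is $t_0>0$ such that $d\lambda_t$ is compatible with $J$ on all of $N$ for $0<t\le t_0$, and on $\{r>0\}$ for $t=0$.

On $\{r\ge2\}$ we have $\lambda_t=P_0\,d\theta+P\cdot dx$, where $P_0=e^sQ$ and $P=e^{-s/2}D\phi_0$. The Liouville field there is $P_0\partial_{P_0}+P\cdot\partial_P$. Since $P_0|P|^2=r^2$, it points transversally out of $\{r\le3\}$. Hence $(\{r\le3\},d\lambda_{t_0})$ is a strong symplectic filling of its boundary.

Every strong symplectic filling of a contact manifold embeds in a closed symplectic manifold of the same dimension \cite[Corollary 1.9]{CE}. Let $(M,\Omega)$ be such a manifold. Extend $J$ from $\{r\le5/2\}$ to an $\Omega$-compatible structure on $M$, and set
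$$\ti\omega_t=\Omega+d(\lambda_t-\lambda_{t_0}),\qquad\sigma_t=\ti\omega_t^3.$$
The form $\lambda_t-\lambda_{t_0}$ is supported in $\{r\le2\}$. So for $t>0$, $\ti\omega_t$ is compatible with $J$ and cohomologous to $\Omega$. On $\{r\le1\}$ the form $\sigma_t$ does not depend on $t$. Elsewhere it is smooth in $t$ and positive, up to and including $t=0$. Hence $\sigma_t$, $0\le t\le t_0$, is a smooth path of volume forms. Part (i) now follows from \eqref{blowup}.

For (ii), take any $n\ge3$ and suppose that $\omega'$ is a solution for $\sigma_0$. For $t>0$ we have $\int_M\omega'\wedge\ti\omega_t^{n-1}=\int_M\sigma_0$. By Fatou's lemma,
$$\int_{M\setminus\{r=0\}}\omega'\wedge\ti\omega_0^{n-1}\le\int_M\sigma_0.$$
By \eqref{AMGM} the integrand is at least $\sigma_0$. So equality holds pointwise, and $\omega'=\ti\omega_0$ off $\{r=0\}$. This is impossible, because $\phi_0'/r$ is unbounded.\hfill$\square$

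\end{document}
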